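\documentclass[letterpaper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\rank}{\textnormal{\scshape Rank}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bi}{\mathbf{i}}
\let\phi=\varphi

\title{Lower Bounds for Succinct Range Counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Range counting is the rank problem in $d$ dimensions: store an array of $n$ entries with little redundancy, and report the sum of the entries in a query range. Arithmetic models predict that halfspaces cost $n^{1-1/d}$ time, and that boxes cost one logarithmic factor per dimension. We prove both kinds of bound for succinct data structures in the cell-probe model, with no restriction on the encoding or on the query algorithm.

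For halfspaces and word-size entries, the query time is $\Theta(n^{1-1/d})$ for every redundancy up to $n^{1/d-\eps}$ words. For boxes in a bit array, $r$ bits of redundancy force time $\Omega\big((\lg(n/r)/\lg w)^d\big)$ with $w$-bit cells. The case $d=1$ is the rank lower bound of P\v{a}tra\c{s}cu and Viola. The box bound also holds for integer arrays of bounded Euclidean norm, where we show that the exponent $d$ is optimal.
\end{abstract}

\section{Introduction}

\subsection{The Complexity of Range Counting}

Let $A$ be an array indexed by the grid $\{0,\dots,N-1\}^d$, with $n=N^d$ entries. Suppose we may use only $r$ bits more than are needed to write $A$ down. How fast can we add up the entries in a halfspace, or in a box? In one dimension, both questions are the rank problem. P\v{a}tra\c{s}cu~\cite{Pat09} (see also P\v{a}tra\c{s}cu and Viola~\cite{PV10}) proved that it needs time $\Omega(\lg(n/r)/\lg w)$. The data structures of P\v{a}tra\c{s}cu~\cite{Pat08} and Yu~\cite{Yu19} essentially match this.

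In higher dimensions, the two questions lead to the two main branches of range searching. For halfspaces, linear space and time $O(n^{1-1/d})$ are achieved by partition trees~\cite{Mat93}, or by prefix sums along a path of low crossing number~\cite{CW89}. Chazelle~\cite{Cha89} showed that this is optimal in the semigroup model, up to a logarithmic factor. For boxes on general point sets, he showed that each dimension costs another logarithmic factor in that model~\cite{Cha90}. Larsen~\cite{Lar14} proved dynamic bounds of both kinds when subtraction is allowed but coefficients are bounded.

The cell-probe model has lagged far behind. To our knowledge, the highest bounds for range counting are logarithmic for static problems~\cite{Pat07}, and $\Omega((\lg n/\lg\lg n)^2)$ for dynamic ones~\cite{Lar12a,Par26}. These bounds tolerate generous space, but they do not grow with the dimension. We show that for succinct data structures, both phenomena can be proved in the cell-probe model.

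Throughout, $d$ is a constant, $N$ is a large power of two, and cells have $w\ge\lg n$ bits. Queries are deterministic and adaptive, and make at most $t$ probes.

\begin{theorem}\label{thm:half}
Let $d\ge2$, let the entries of $A$ have $b\le w$ bits, and let a query ask for the sum modulo $2^b$ of the entries in a halfspace. A data structure of $nb+r$ bits must have
\[
 t=\Omega\Big(\frac{1}{\lg^2 n}\cdot\min\Big\{\frac{b}{w}\,n^{1-1/d},\ \frac{nb}{r}\Big\}\Big).
\]
Moreover, if $r\le w\cdot n^{1/d-\eps}$ for a constant $\eps>0$, then $t=\Omega\big(\frac bw\, n^{1-1/d}\big)$.
\end{theorem}

For $b=w$, the second bound is tight up to a constant factor. Indeed, we can replace each row of $A$ by its prefix sums, with no redundancy, and a halfspace meets each of the $n^{1-1/d}$ rows in a prefix or a suffix. The path of~\cite{CW89} gives the same bound for weights on any fixed point set.

For a bit array with exact counts, one succinct rank structure answers a query in time $O(n^{1-1/d}\lg n)$. Counts determine parities, so with $w=\lg n$ the theorem is tight up to logarithmic factors for all $\lg^2 n\le r\le n^{1/d}$. It also applies to simplices and balls, since these can imitate any halfspace on the grid.

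For boxes, it suffices to consider the queries $\rank(q)=\sum_{a\le q}A[a]$, where points are compared in every coordinate.

\begin{theorem}\label{thm:box}
Let $d\ge1$ and $1\le r\le n$. A data structure that stores a bit array in $n+r$ bits and supports $\rank$ must have
$t=\Omega\big((\lg(n/r)/\lg w)^d\big)$.
\end{theorem}

A table of all the answers has constant query time, so this dependence on the dimension is caused entirely by succinctness. We do not know a matching upper bound for bit arrays when $d\ge2$. We do have one when the array is bounded in Euclidean norm. Let $\ball(\sigma)=\{A\in\Z^n : \|A\|_2\le\sigma\sqrt n\}$.

\begin{theorem}\label{thm:ball}
Let $w\le n$, and consider $\rank$ queries on arrays $A\in\ball(n)$, stored in $\lg|\ball(n)|+r$ bits. The bound of Theorem~\ref{thm:box} holds for this problem. Conversely, one can achieve $r=O(w)$ and
$t=O\big((\lg n/\lg\frac{2w}{\lg n})^d\big)$.
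\end{theorem}

Hence, for $w\ge\lg^2n$, this problem has complexity $\Theta((\lg n/\lg w)^d)$ for every redundancy from $O(w)$ to $n^{1-\eps}$. For $w=\lg n$, the bounds differ by a factor $(\lg\lg n)^d$.

None of our lower bounds is informative when the redundancy is linear in the input size. A superlogarithmic bound in that regime remains open.

\subsection{Earlier Lower Bounds for Succinct Structures}

G\'al and Miltersen~\cite{GM07} gave the first trade-offs in the unrestricted model, for problems whose answers form an error-correcting code. The halfspace answers have relative distance only about $n^{-1/d}$, so this method stops near $rt\approx n^{1-1/d}$. That bound starts to decay as soon as any redundancy is allowed. Theorem~\ref{thm:half} shows that the query time stays at $n^{1-1/d}$, up to logarithms, until $rt\approx n$. We know of no explicit problem with polynomially many queries for which a cell-probe bound passes this point by more than logarithmic factors. See~\cite{DGW19} for the connection to matrix rigidity.

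Golynski~\cite{Gol09} proved his bound for permutations by deleting rarely probed cells. Cell sampling~\cite{PTW10,Lar12b} deletes random cells and decodes from the queries that survive. Our proof for halfspaces starts from these two ideas, and separates likely from unlikely probes as Katz and Trevisan~\cite{KT00} do for locally decodable codes. The new part is the decoder, which recovers the array through slabs of geometrically increasing width.

The rank bound of~\cite{Pat09,PV10} publishes frequently probed cells in rounds, and gains one probe per round. The method was extended to range minima by Liu and Yu~\cite{LY20}, and to sampling by Viola~\cite{Vio23}. There is only room for $k=O(\lg(n/r)/\lg w)$ rounds, in any dimension. We keep these rounds, but gain $\Omega(k^{d-1})$ probes in a typical one, by showing that boxes of equal volume and different shapes are served by different cells. This step is modeled on Roth's method in discrepancy theory~\cite{Rot54}. We also use a form of presampling~\cite{Unr07,CDGS18} to make the unpublished memory look uniform.

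The upper bound in Theorem~\ref{thm:ball} combines~\cite{Pat08} with the Haar transform, which Meng et al.~\cite{MWXO23} used to generate range sums of Gaussian variables.

\section{The Proof for Halfspaces}

\subsection{A Packing Bound}

We name the halfspace $\{x:\ip\theta x\le z\}$ by the pair $(\theta,z)$, where $\theta$ is a unit vector and $|z|\le L=\sqrt d\,N+1$. Let $\lambda$ be the product of the uniform probability measure on $\theta$ and the length measure on $z$. We may assume that halfspaces containing the same grid points are handled identically, so all sets below are measurable. Since $d\ge2$, there is a constant $C\ge1$ such that, for all points $a\ne a'$ and all $\omega>0$,
\begin{equation}\label{eq:slab}
 \Pr_\theta\big[\,|\ip\theta{a-a'}|\le\omega\,\big]\le\frac{C\omega}{\|a-a'\|}.
\end{equation}

The proof has a parameter $\gamma$, with $1/\lg n\le\gamma\le1/(16d)$. Set
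\[
 \ell=\frac{\gamma^2}{20C},\qquad J=\lg n,\qquad
 \omega_j=2^{j-J}\cdot\frac{\gamma}{10C}\quad(0\le j\le J).
\]
Call a set $Q$ of halfspaces \emph{light} if $\lambda(Q)\le\ell$. For a grid point $a$, let $T_j(a)$ be the set of halfspaces with $|z-\ip\theta a|<\omega_j$. It has measure $2\omega_j$. The grid points around which $Q$ is dense at scale $j$ are
\[
 H_j(Q)=\{a:\lambda(Q\cap T_j(a))\ge\gamma\omega_j\}.
\]

\begin{lemma}\label{lem:pack}
If $Q$ is light and $H\subseteq H_j(Q)$, then
$\lambda\big(Q\cap\bigcup_{a\in H}T_j(a)\big)\ge|H|\gamma\omega_j/2$.
In particular, $|H_j(Q)|\le2\ell/(\gamma\omega_j)$. Furthermore, $H_J(Q)=\emptyset$.
\end{lemma}

\begin{proof}
Distinct grid points are at distance at least 1. By \eqref{eq:slab}, $\lambda(T_j(a)\cap T_j(a'))\le4C\omega_j^2$. By inclusion--exclusion, the measure in the lemma is at least
\[
 |H|\gamma\omega_j-\tbinom{|H|}2\cdot4C\omega_j^2\ \ge\ |H|\omega_j\,(\gamma-2C|H|\omega_j).
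\]
This proves the claim whenever $|H|\omega_j\le\gamma/(4C)$.

Suppose $H_j(Q)$ itself were larger than that. As $\omega_j\le\gamma/(10C)$, it would have a subset $H$ with $0.15\,\gamma/C\le|H|\omega_j\le\gamma/(4C)$. This gives $\lambda(Q)\ge0.075\,\gamma^2/C>\ell$, a contradiction. The last statement holds because $\gamma\omega_J=2\ell$.
\end{proof}

\subsection{Cell Elimination}

Fix an input $A$, and with it the contents of all $s=\lceil(nb+r)/w\rceil$ cells. Let $Q_c$ be the set of halfspaces whose queries probe cell $c$. Call $c$ light if $Q_c$ is light. No query makes more than $t$ probes, so for every set $X$ of halfspaces,
\begin{equation}\label{eq:load}
 \sum_c\lambda(Q_c\cap X)\le t\,\lambda(X).
\end{equation}
For a set $I$ of cells, write $Q_I=\bigcup_{c\in I}Q_c$. Our main lemma, proved in Section~\ref{sec:peel}, says that random light cells can be erased without losing any information.

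\begin{lemma}\label{lem:erase}
Let $p=\delta\gamma n^{-8\gamma}/(t\lg n)$, for a small enough constant $\delta>0$. Let $I$ contain each light cell independently with probability $p$. With probability $1-o(1)$, no other array has the same answers as $A$ on all halfspaces outside $Q_I$.
\end{lemma}

We now derive Theorem~\ref{thm:half}. Assume that
\begin{equation}\label{eq:fast}
 t\le\frac{\ell\,nb}{4Lw}=\Theta\Big(\gamma^2\,\frac bw\,n^{1-1/d}\Big).
\end{equation}
By \eqref{eq:load}, $\sum_c\lambda(Q_c)\le2Lt\le\ell s/2$. So on every input, at least half of the cells are light. Also, \eqref{eq:fast} gives $ps=\Omega(n^{1/d-8\gamma}/\lg n)$, which tends to infinity.

Let $I_0$ contain each cell independently with probability $p$, and let $I(A)$ be the set of cells of $I_0$ that are light on input $A$. For each $A$, with probability $1-o(1)$, we have $|I_0|\le2ps$ and $|I(A)|\ge ps/4$, and the conclusion of Lemma~\ref{lem:erase} holds. Fix an $I_0$ for which all this is true for at least half of the inputs.

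We encode such an input by two components:
\begin{enumerate}
\item the set $I(A)$, as a subset of $I_0$, in at most $2ps$ bits;
\item the contents of the cells outside $I(A)$, in at most $sw-psw/4$ bits.
\end{enumerate}
If $A'$ has the same encoding as $A$, then every query that avoids $I(A)$ on input $A$ runs identically on $A'$. By the lemma, $A'=A$. Hence $nb-1\le sw-ps(w/4-2)$. Since $sw<nb+r+w$ and $ps$ is large, we obtain $r\ge psw/8$. Our two estimates $sw\ge nb$ and $ps=\Omega(n^{1/d-8\gamma}/\lg n)$ turn this into
\[
 r=\Omega\Big(\frac{\gamma\,n^{1-8\gamma}\,b}{t\lg n}\Big)
 \qquad\text{and}\qquad
 r=\Omega\Big(\frac{w\,n^{1/d-8\gamma}}{\lg n}\Big).
\]

Take $\gamma=1/\lg n$. Then either \eqref{eq:fast} fails or $rt=\Omega(nb/\lg^2n)$, which is the first claim of the theorem. Next take $\gamma=\min\{\eps,1/d\}/16$. If $r\le w\,n^{1/d-\eps}$, the second bound is violated, so \eqref{eq:fast} fails. This is the second claim.

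\subsection{A Peeling Argument}\label{sec:peel}

It remains to prove Lemma~\ref{lem:erase}. Two parallel queries reveal the sum in a slab, and a thin enough slab isolates one entry. An entry escapes this only if an erased cell blocks many of the slabs around it. By Lemma~\ref{lem:pack}, few entries escape. The remaining ones can then be isolated from each other by wider slabs, which are harder to block, and we repeat.

Below, $c$ ranges over light cells, and $H_j(c)$ stands for $H_j(Q_c)$.

\paragraph{The test.}
The \emph{$j$-test} of a point $a$ picks $\theta$ uniformly and $u\in(0,\omega_j)$ uniformly. It asks the two queries $(\theta,\ip\theta a\pm u)$. The difference of the answers is the sum in a slab that contains $a$.

Each query is uniform on one half of $T_j(a)$. So the test probes $c$ with probability at most $\lambda(Q_c\cap T_j(a))/\omega_j$. Let $x_j(c,a)$ be this quantity if $a\notin H_j(c)$, and zero otherwise. By the definition of $H_j$ and by \eqref{eq:load},
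\[
 x_j(c,a)\le\gamma,\qquad\sum_c x_j(c,a)\le2t.
\]

For $j\ge1$, inequality \eqref{eq:slab} shows that the slab contains a point of $H_{j-1}(c)\setminus\{a\}$ with probability at most
\[
 y_j(c,a)=\sum_{a'\in H_{j-1}(c)\setminus\{a\}}\frac{C\omega_j}{\|a-a'\|}.
\]
Put $y_0(c,a)=0$. We claim that
\[
 y_j(c,a)\le\gamma,\qquad\sum_c y_j(c,a)=O\big(\tfrac1\gamma\, t\lg n\big).
\]
For the first bound, Lemma~\ref{lem:pack} gives $y_j(c,a)\le C\omega_j\cdot2\ell/(\gamma\omega_{j-1})=\gamma/5$.

For the second, fix a radius $\varrho\ge1$. If $\|a-a'\|\le\varrho$, then $T_{j-1}(a')$ lies in the set $X$ of halfspaces with $|z-\ip\theta a|\le\varrho+1$, and $\lambda(X)\le4\varrho$. Apply Lemma~\ref{lem:pack} to the points of $H_{j-1}(c)$ within distance $\varrho$ of $a$, and sum over $c$ using \eqref{eq:load}:
\[
 \sum_c\big|\{a'\in H_{j-1}(c):\|a-a'\|\le\varrho\}\big|\le\frac{8\varrho t}{\gamma\omega_{j-1}}.
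\]
So the points at distance in $(\varrho/2,\varrho]$ contribute at most $32Ct/\gamma$ to $\sum_c y_j(c,a)$. Summing over the $O(\lg n)$ radii $\varrho=1,2,4,\dots$ proves the claim.

\paragraph{The random erasure.}
For fixed $a$ and $j$, let $S_j(a)=\sum_{c\in I}\big(x_j(c,a)+y_j(c,a)\big)$. This is a sum of independent terms in $[0,2\gamma]$. Its mean is $m=O(\delta n^{-8\gamma})$, so $2em\le n^{-8\gamma}$ when $\delta$ is small. By the Chernoff bound,
\[
 \Pr\big[S_j(a)\ge\tfrac12\big]\le(2em)^{1/(4\gamma)}\le n^{-2}.
\]
With probability $1-o(1)$, we therefore have $S_j(a)<1/2$ for all $a$ and $j$. Fix such an $I$.

\paragraph{The peeling.}
Let $A'$ have the same answers as $A$ outside $Q_I$, and let $D$ be the set of points where the two arrays differ. Every test of a point $a\in D$ either asks a query in $Q_I$, or has a second point of $D$ in its slab. Otherwise, the two arrays would have equal sums in a slab where they differ in exactly one entry.

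Let $U_j=\bigcup_{c\in I}H_j(c)$. We show by induction that $D\subseteq U_j$ for all $j$. Suppose $a\in D\setminus U_j$, and run its $j$-test. Since $a\notin U_j$, the test asks a query in $Q_I$ with probability at most $\sum_{c\in I}x_j(c,a)$. The probability that the slab contains a second point of $D$ is at most:
\begin{itemize}
\item $nC\omega_0=\gamma/10$ when $j=0$, by \eqref{eq:slab};
\item $\sum_{c\in I}y_j(c,a)$ when $j\ge1$, because $D\subseteq U_{j-1}$.
\end{itemize}
The total is at most $S_j(a)+\gamma/10<1$, which contradicts the previous paragraph.

Finally, $U_J=\emptyset$ by Lemma~\ref{lem:pack}. So $D$ is empty and $A'=A$. \qed

\section{The Proof for Boxes}

We prove a statement that covers both kinds of array. Write $D(\cdot\|\cdot)$ for relative entropy in bits, and $U$ for uniformly random memory. Let $\mu$ be a distribution on the integers with variance $\varsigma^2>0$ and third absolute central moment $O(\varsigma^3)$.

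\begin{theorem}\label{thm:gen}
Let $Z$ be a random memory, and $A$ an array determined by $Z$, whose $\rank$ queries can be answered with $t$ probes to $Z$. If $D(Z\|U)\le\rho$ and $D(A\|\mu^n)\le\rho$, where $1\le\rho\le n$, then $t=\Omega\big((\lg(n/\rho)/\lg w)^d\big)$.
\end{theorem}

For Theorem~\ref{thm:box}, let $A$ be uniform and let $\mu$ be a fair bit. The memory determines $A$, so $D(Z\|U)\le r+w$. Replacing $r$ by $r+O(w)$ changes $\lg(n/r)/\lg w$ by only $O(1)$, and the bound is trivial when this ratio is bounded.

The size of the memory plays no role in Theorem~\ref{thm:gen}. So it also bounds the number of seed words needed to generate a range sum of independent variables, the problem studied in~\cite{MWXO23}.

To prove the theorem, we may assume that $k=\lg(n/\rho)/\lg w$ exceeds a large constant. We may also assume $t\le w^d$, since $k\le w$. Let $B$ be the least power of two with $B\ge w^{4d+2}$, and let
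\[
 J=\Big\lfloor\frac{\lg(n/\rho)}{2d\lg B}\Big\rfloor=\Theta(k).
\]
A \emph{shape} is a vector $e$ of $d$ positive integers, whose \emph{level} $j=\sum_i e_i$ is at most $J$. Since $B^J\le N$, the shape partitions the grid into $n/B^j$ \emph{tiles} with sides $B^{e_1},\dots,B^{e_d}$. The number of shapes of level $j$ is $K_j=\binom{j-1}{d-1}\le w^{d-1}$.

\subsection{A Correlation Bound}

Let $\alpha\le10^{-6}/(2d)$ be a constant whose inverse is a power of two. A \emph{large box} of a tile $R$ is a box $P=\prod_i(l_i,u_i]$, where $l_i$ lies in the first $\alpha$ fraction of the $i$-th side of $R$, and $u_i$ lies in the last $\alpha$ fraction. Let $f_P\in\{0,1\}$ indicate that the sum of $A$ over $P$ exceeds its mean under $\mu^n$. This bit is determined by the $\rank$ queries at the $2^d$ corners of $P$.

\begin{lemma}\label{lem:correl}
Suppose the entries in $R$ are within statistical distance $0.01$ of independent samples from $\mu$. Then $\cov(f_P,f_{P'})\ge0.2$ for all large boxes $P,P'$ of $R$.
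\end{lemma}

\begin{proof}
First let the entries be independent, and subtract their mean. All large boxes contain a common core $P_0$ with $|P_0|\ge(1-2d\alpha)|R|$. Let $\Delta=0.01\,\varsigma\sqrt{|R|}$. By the Berry--Esseen theorem, the sum over $P_0$ exceeds $\Delta$ with probability at least $0.49$. It is also below $-\Delta$ with probability at least $0.49$.

By Chebyshev's inequality, the sum over $P\setminus P_0$ reaches $\Delta$ in absolute value with probability at most $0.01$. The same holds for $P'$. So each of the events $f_P=f_{P'}=1$ and $f_P=f_{P'}=0$ has probability at least $0.47$.

Under the actual distribution, each has probability at least $0.46$. The covariance of two bits is $p_{11}p_{00}-p_{10}p_{01}$, which is at least $0.46^2-0.04^2>0.2$.
\end{proof}

\subsection{Cell-Probe Elimination}

We publish cells by a deterministic process, which sees only the cells it has already published. A \emph{state} $\pi$ is the history of the process. Probabilities ``in state $\pi$'' are conditioned on reaching $\pi$. In the current state, define
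\[
 \phi_c(q)=\Pr[\,\rank(q)\text{ probes }c\mid\pi\,],\qquad W_c=\sum_q\phi_c(q).
\]
We call $W_c$ the \emph{weight} of $c$. In every state, $\sum_cW_c\le nt$.

Let $\tau=2^{d+1}t$ and $\eta=0.03$. A \emph{distinguisher} is a decision tree of depth at most $\tau$ on the unpublished cells, whose transcript in state $\pi$ is at statistical distance more than $\eta$ from its transcript on uniform memory.

The process runs through the levels $j=J,J-1,\dots,d$. At level $j$, it applies the following rules until neither is possible:
\begin{enumerate}
\item If an unpublished cell has weight above $B^{j+1/2}$, \emph{select} it and publish it.
\item If there is a distinguisher, run it and publish the cells that it probes.
\end{enumerate}
Each step publishes a new cell, so this ends in some state $\pi_j$. Let $C_j$ be the set of unpublished cells with weight above $B^{j-1/2}$ in state $\pi_j$. The process selects all of $C_j$, publishes it, and moves to the next level.

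A cell is selected at most once. Its weight at that moment is the conditional expectation of the number of queries that really probe it. Summing over cells,
\begin{equation}\label{eq:budget}
 \E\Big[\sum_{c\text{ selected}}(\text{weight of $c$ when selected})\Big]\le nt.
\end{equation}

\begin{lemma}\label{lem:cheap}
For every level $j$, we have $H(\pi_j)+\rho=o(n/B^j)$.
\end{lemma}

\begin{proof}
Every cell selected before $\pi_j$ had weight above $B^{j+1/2}$. By \eqref{eq:budget}, the expected number of such cells is at most $nt/B^{j+1/2}$.

For the second rule, consider the relative entropy of the unpublished cells with respect to uniform. It starts at most $\rho$ and is never negative. By the chain rule, each step lowers its expectation by the relative entropy of the step's transcript. For a distinguisher, this is at least $\eta^2$ by Pinsker's inequality. So the second rule publishes at most $\tau\rho/\eta^2$ cells in expectation.

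The contents of the published cells, listed in order, are a prefix-free encoding of $\pi_j$. Hence
\[
 H(\pi_j)\le\frac{wt}{\sqrt B}\cdot\frac n{B^j}+O(wt\rho).
\]
Now $wt=o(\sqrt B)$, and $n/B^j\ge\rho\sqrt{n/\rho}\ge\rho B$.
\end{proof}

The next lemma, proved in Section~\ref{sec:orth}, says that an average query makes $\Omega(1)$ probes to $C_j$ for \emph{each shape} of level $j$.

\begin{lemma}\label{lem:main}
With weights taken in state $\pi_j$, we have $\E\big[\sum_{c\in C_j}W_c\big]=\Omega(nK_j)$.
\end{lemma}

Together with \eqref{eq:budget}, this gives $t=\Omega\big(\sum_jK_j\big)=\Omega\big(\binom Jd\big)=\Omega(k^d)$, which proves Theorem~\ref{thm:gen}.

\subsection{An Orthogonality Argument}\label{sec:orth}

We work in state $\pi_j$, where no distinguisher exists. Published cells are constants, and $c$ ranges over the unpublished ones.

\paragraph{Correlated answers share cells.}
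Let $f$ and $g$ be Boolean decision trees of depth at most $\tau/2$. Let $\delta_c(f)$ be the probability that $f$ probes $c$ in this state. We claim that
\begin{equation}\label{eq:cov}
 \cov(f,g)\le\sum_c\delta_c(f)\,\delta_c(g)+3\eta.
\end{equation}
Run $f$ on a memory $Y$, and $g$ on an independent memory $Y'$. Let $\mathcal E$ be the event that both output 1, or that the two runs probe a common address.

Suppose first that $Y$ and $Y'$ are uniform. Form $Y''$ by taking from $Y$ the cells that $f$ probed, and all other cells from $Y'$. Then $Y''$ is uniform and $f(Y'')=f(Y)$. Also $g(Y'')=g(Y')$, unless the runs probed a common address. So on uniform memory, $\Pr[f=g=1]\le\Pr[\mathcal E]$.

Now give all memories their distribution in state $\pi_j$. The left side changes by at most $\eta$, since running $f$ and then $g$ is a tree of depth $\tau$. The right side changes by at most $2\eta$, since it depends on two independent transcripts. Finally, $\Pr[\mathcal E]\le\E f\cdot\E g+\sum_c\delta_c(f)\delta_c(g)$. This proves \eqref{eq:cov}.

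\paragraph{One shape.}
For a function $\phi$ on the grid, let $\|\phi\|^2=\frac1n\sum_q\phi(q)^2$, and let $\phi(R)$ be its average over a tile $R$. Let $\Pi_e$ be the operator that replaces $\phi$ by its average on each tile of shape $e$. We show that for every shape $e$ of level $j$,
\begin{equation}\label{eq:one}
 \E\Big[\sum_c\|\Pi_e\phi_c\|^2\Big]\ge\kappa,\qquad\text{where }\kappa=\alpha^{2d}/20.
\end{equation}

Call a tile \emph{good} if it satisfies the hypothesis of Lemma~\ref{lem:correl} in state $\pi_j$. The relative entropy of $A$ in this state, with respect to $\mu^n$, has expectation
\[
 D(A\|\mu^n)+I(A;\pi_j)\le\rho+H(\pi_j)=o(n/B^j).
\]
Since $\mu^n$ is a product distribution, this relative entropy is at least the sum of those of the $n/B^j$ tiles. By Pinsker's inequality, each bad tile contributes $\Omega(1)$. So in expectation, at least half of the tiles are good.

In a good tile $R$, choose two large boxes $P,P'$ uniformly and independently. By Lemma~\ref{lem:correl} and \eqref{eq:cov}, we always have $\sum_c\delta_c(f_P)\delta_c(f_{P'})\ge0.1$. The corners of $P$ are uniform in disjoint parts of $R$, each of size $\alpha^d|R|$. Thus $\E_P[\delta_c(f_P)]\le\alpha^{-d}\phi_c(R)$. By independence, $\sum_c\phi_c(R)^2\ge\alpha^{2d}/10$. Averaging over tiles and states gives \eqref{eq:one}.

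\paragraph{All shapes.}
Suppose $\Pi$ averages over tiles of volume at least $v$. The function $\Pi\phi_c$ is nonnegative, has mean $W_c/n$, and is bounded by $W_c/v$. So for any threshold $W$,
\begin{equation}\label{eq:small}
 \sum_{c:\,W_c\le W}\|\Pi\phi_c\|^2\le\frac Wv\sum_c\frac{W_c}n\le\frac{tW}v.
\end{equation}
We use this twice. First, the cells outside $C_j$ have weight at most $B^{j-1/2}$. They contribute at most $t/\sqrt B$ to \eqref{eq:one}.

Second, for distinct shapes $e,e'$ of level $j$, the product $\Pi_e\Pi_{e'}$ averages over tiles with sides $B^{\max\{e_i,e'_i\}}$. These have volume at least $B^{j+1}$. All unpublished cells have weight at most $B^{j+1/2}$, so $\sum_c\|\Pi_e\Pi_{e'}\phi_c\|^2\le t/\sqrt B$.

The operators $\Pi_e$ are commuting orthogonal projections, so they have a common orthonormal eigenbasis. If a basis vector is fixed by $m$ of them, then $1\ge m-\binom m2$. Therefore
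\[
 \frac{W_c}n\ \ge\ \|\phi_c\|^2\ \ge\ \sum_e\|\Pi_e\phi_c\|^2-\sum_{\{e,e'\}}\|\Pi_e\Pi_{e'}\phi_c\|^2,
\]
where the sums are over shapes, and pairs of distinct shapes, of level $j$. Summing over $C_j$,
\[
 \frac1n\,\E\Big[\sum_{c\in C_j}W_c\Big]\ \ge\ K_j\Big(\kappa-\frac t{\sqrt B}\Big)-K_j^2\cdot\frac t{\sqrt B}.
\]
Since $K_jt/\sqrt B\le w^{-2}$, the right side is at least $\kappa K_j/2$. This proves Lemma~\ref{lem:main}. \qed

\section{Arrays of Bounded Norm}

In this section we prove Theorem~\ref{thm:ball}.

\subsection{A Volume Bound}

Let $V(\sigma)$ be the volume of the Euclidean ball of radius $\sigma\sqrt n$ in $\mathbb R^n$. It is proportional to $\sigma^n$, and Stirling's formula gives $\lg V(\sigma)=n\lg(\sqrt{2\pi e}\,\sigma)-O(\lg n)$. Placing a unit cube around each lattice point shows that
\begin{equation}\label{eq:vol}
 V(\sigma-\tfrac12)\le|\ball(\sigma)|\le V(\sigma+\tfrac12).
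\end{equation}
In particular, $|\ball(n+O(1))|=O(|\ball(n)|)$.

For the lower bound, let $A$ be uniform in $\ball(n)$. Let $\mu(y)$ be proportional to $e^{-y^2/(2n^2)}$ on $\Z$. This distribution has variance $\Theta(n^2)$ and third absolute moment $O(n^3)$. Its normalizing sum is at most $1+\sqrt{2\pi}\,n$. Since $\|A\|_2^2\le n^3$,
\[
 D(A\|\mu^n)\le n\lg\big(\sqrt e\,(1+\sqrt{2\pi}\,n)\big)-\lg|\ball(n)|=O(\lg n),
\]
by \eqref{eq:vol}. So Theorem~\ref{thm:gen} applies with $\rho=r+O(w)$.

\subsection{A Matching Data Structure}

We use the following result on augmented B-trees. Its lookup tables do not depend on the input, so they are free in the cell-probe model.

\begin{theorem}[P\v{a}tra\c{s}cu~\cite{Pat08}]\label{thm:tree}
Consider a complete $\beta$-ary tree with a symbol at each of its $m$ leaves, and a label from a set $\Phi$ at each node. A leaf's label is a function of its symbol. An internal node's label is a function of its children's labels and the size of its subtree. Assume $\beta=O(w/\lg(m+|\Phi|))$. If $M$ symbol sequences produce a given root label, then, given that label, any of them can be stored in $\lg M+2$ bits. A query can walk from the root to a leaf in $O(\log_\beta m)$ probes, seeing the labels of all children of the nodes on its way.
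\end{theorem}

\paragraph{The transform.}
For $1\le i<N$, let $I_i=[i-2^a,i+2^a)$, where $2^a$ is the largest power of two dividing $i$. Let $g_i$ be the indicator of the left half of $I_i$, and let $h_i=2g_i-\mathbf 1_{I_i}$ be the Haar function. Put $g_0=h_0=1$. We say that 0 \emph{precedes} all other indices, and that $i'$ precedes $i$ if $I_{i'}\supsetneq I_i$. Let $\Lambda(x)=\{0\}\cup\{i:x\in I_i\}$, a set closed under predecessors.

By induction from the top, the indicator of a dyadic interval is an integer combination of $g_0$ and the $g_i$ whose intervals $I_i$ strictly contain it. This has three consequences:
\begin{itemize}
\item the $g_i$ form a basis of $\Z^N$;
\item for $i\ge1$, the function $h_i-2g_i$ is an integer combination of preceding $g_{i'}$;
\item the indicator of $[0,x]$ is a combination of the $g_i$ with $i\in\Lambda(x)$.
\end{itemize}

For $\bi=(i_1,\dots,i_d)$, let $g_\bi$ and $h_\bi$ be the tensor products, and order these indices coordinatewise. Let $v_\bi$ be the size of the support of $h_\bi$, and let $m_\bi=2^{|\{l\,:\,i_l\ne0\}|}$. We will store the integers
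\[
 u_\bi=\lfloor\ip{h_\bi}A/m_\bi\rfloor.
\]
Each $u_\bi$ equals $\ip{g_\bi}A$ plus an integer function of the preceding values $\ip{g_{\bi'}}A$. So $A\mapsto u$ is a bijection of $\Z^n$. Moreover, $\rank(q)$ is determined by the $u_\bi$ with $\bi\in\Lambda(q_1)\times\dots\times\Lambda(q_d)$.

Define $\cost(u)=\sum_\bi(m_\bi u_\bi)^2/v_\bi$, an integer multiple of $1/n$. The Haar functions are orthogonal, so $\|A\|_2^2=\sum_\bi\ip{h_\bi}A^2/v_\bi$. Since $|m_\bi u_\bi-\ip{h_\bi}A|\le2^d$, the triangle inequality gives
\[
 \big|\sqrt{\cost(u)}-\|A\|_2\big|\le2^d\sqrt n.
\]
Call $u$ \emph{cheap} if $\cost(u)\le(n+2^d)^2n$. Every input maps to a cheap vector, and every cheap vector comes from $\ball(n+2^{d+1})$. So there are only $O(|\ball(n)|)$ cheap vectors. Their coordinates have $O(\lg n)$ bits.

\paragraph{The layout.}
Let $\beta$ be the largest power of two not exceeding $2(w/\lg n)^{1/d}$. The intervals $I_i$ form a binary tree. Cut it into subtrees with $\lg\beta$ levels, and add index 0 to the top one. This splits the indices into \emph{groups} of size at most $\beta$, and each $\Lambda(x)$ meets $O(\log_\beta n)$ groups.

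Let $N'$ be $N$ rounded up to a power of $\beta$. Each tuple of $d-1$ groups receives a run of $N'$ consecutive leaves. Leaf $i$ of the run holds the $u_\bi$ that have $i_d=i$ and their other coordinates in these groups. There are at most $\beta^{d-1}$ of them. We pad with empty leaves up to a power of $\beta$.

The symbol of a leaf consists of its position and its list of values. The label of a node consists of the symbol of its leftmost leaf and the cost of the values below it. The label is replaced by $\bot$ in the following cases:
\begin{itemize}
\item the node is a leaf whose list has the wrong length for its position;
\item a child has label $\bot$, or the cost exceeds $(n+2^d)^2n$;
\item the positions in consecutive children's labels do not increase by the number of leaves below a child.
\end{itemize}
A sequence whose root label has position 0 is thus exactly the layout of a cheap vector. Labels have $O(\beta^{d-1}\lg n)=O(w/\beta)$ bits, so Theorem~\ref{thm:tree} applies. Including the root label, we use $\lg|\ball(n)|+O(w)$ bits.

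\paragraph{The query.}
For each of the $O(\log_\beta^{d-1}n)$ relevant tuples of groups, walk to leaf $q_d$ of its run. We claim that this reveals every leaf $i\in\Lambda(q_d)$ of the run. Leaf 0 is the leftmost leaf of the node spanning the run. For $i\ge1$, let $|I_i|=2^{a+1}$ and $\beta^l\le2^a<\beta^{l+1}$. Then $I_i$ lies below the node with $\beta^{l+1}$ leaves on our walk, and $i$ is a multiple of $\beta^l$. So $i$ is the leftmost leaf of a child of that node, and its symbol appears in that child's label.

The total is $O(\log_\beta^dn)$ probes, and $\lg\beta=\Omega(\lg\frac{2w}{\lg n})$. This completes the proof of Theorem~\ref{thm:ball}. \qed

\end{document}
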